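\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
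\DeclareMathOperator{\Lie}{Lie}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Transcendence of $p$-adic periods of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a polarized K3 surface over $\Qb$ with good reduction at a place above an odd prime $p$. The coordinates, in algebraic de Rham cohomology, of the class of a divisor on the reduction are $p$-adic periods in the sense of Andr\'e. We prove that if no multiple of the divisor class lifts to $X$, then its pairing with every non-zero de Rham class orthogonal to $\NS(X)$ is transcendental. This determines all linear relations among the periods of one divisor, as predicted by the $p$-adic period conjecture. We also prove that if two non-isogenous elliptic curves over $\Qb$ become isogenous modulo $p$, then $1$ and the four entries of the de Rham matrix of the isogeny are linearly independent over $\Qb$.
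\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The $p$-adic period conjecture}
Schneider proved in 1937 that the non-zero periods of an elliptic curve over $\Qb$ are transcendental. Baker's method \cite{Ba75} and W\"ustholz's analytic subgroup theorem \cite{Wu89} later determined all linear relations among the periods of an abelian variety. The periods of a K3 surface are quadratic in those of its Kuga--Satake variety, so these theorems say much less about them; see \cite{BC16} for what they do give. Far-reaching results on algebraic relations among complex periods were announced in December 2026 (\cite{OA26b}, as reported in \cite{Xi26}). They are not used here.

At a finite place of good reduction there is no lattice of topological cycles. Andr\'e \cite{An90} defined $p$-adic periods by means of rational structures coming from the special fiber. Ancona and Fratila \cite{AF22} developed this for algebraic cycles on an arbitrary reduction. They also formulated a $p$-adic analogue of Grothendieck's period conjecture, according to which all algebraic relations among these numbers are of motivic origin.

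We describe the case of K3 surfaces. Fix embeddings $\Qb\subset\C$ and $\Qb\subset\C_p$. Let $X$ be a primitively polarized K3 surface over $\Qb$. We say that $X$ has \emph{good reduction} if it extends to a primitively polarized K3 surface over the integers of $\overline{\Q}_p$, and we write $\bar X$ for the special fiber. Then $\NS(X)\subset\NS(\bar X)$. By \cite{BO83}, the crystalline class of $v\in\NS(\bar X)$ is a vector
$$v_{\dR}\in H^2_{\dR}(X/\Qb)\otimes\C_p .$$
The \emph{$p$-adic periods} of $v$ are the cup products $\langle\xi,v_{\dR}\rangle\in\C_p$ with $\xi\in H^2_{\dR}(X/\Qb)$. They are algebraic if $\xi$ is in the span of $\NS(X)$. Let $T_{\dR}(X)$ be the orthogonal complement of this span. The first prediction of the conjecture is the following.

\begin{conj}\label{conj}
If $v\in\NS(\bar X)$ does not lie in $\NS(X)\otimes\Q$, then $\langle\xi,v_{\dR}\rangle$ is transcendental for every non-zero $\xi\in T_{\dR}(X)$.
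\end{conj}

Classical $p$-adic transcendence theory deals with logarithms of algebraic points and with Tate uniformization at places of bad reduction, as in \cite{Be76}. The method of $G$-functions \cite{An89} excludes relations of bounded degree when a fiber of a family is very close to a base point in terms of its height. We have not found in the literature a method that applies to a given surface at a given place of good reduction.

\subsection{Main results}
Let $T(X)\subset H^2(X(\C),\Q(1))$ be the orthogonal complement of $\NS(X)$. Its algebra $\cE$ of Hodge endomorphisms is a number field \cite{Za83}.

\begin{thm}\label{main}
Let $p$ be odd and let $X$ be a primitively polarized K3 surface over $\Qb$ with good reduction. Let $F\subset\Qb$ be a totally real number field such that $\cE\otimes F$ is a field. If $v\in\NS(\bar X)\otimes F$ does not lie in $\NS(X)\otimes F$, then $\langle\xi,v_{\dR}\rangle$ is transcendental for every non-zero $\xi\in T_{\dR}(X)$. In particular, Conjecture~\ref{conj} holds for odd $p$.
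\end{thm}

Equivalently, if $\xi_1,\dots,\xi_t$ is a basis of $T_{\dR}(X)$, then the numbers
$$1,\ \langle\xi_1,v_{\dR}\rangle,\ \dots,\ \langle\xi_t,v_{\dR}\rangle$$
are linearly independent over $\Qb$. The condition on $F$ is automatic if $F=\Q$ or $\cE=\Q$. Nothing is assumed about the Picard number of $X$ or the Newton polygon of $\bar X$.

When $\xi$ is a regular $2$-form and $F=\Q$, the period $\langle\xi,v_{\dR}\rangle$ is the obstruction to lifting a multiple of $v$ \cite{BO83}. This obstruction is therefore either zero or transcendental.

For elliptic curves we obtain the following, for every prime $p$.

\begin{thm}\label{ell}
Let $E_1,E_2$ be elliptic curves over $\Qb$ with good reduction, and let $f\colon\bar E_1\to\bar E_2$ be an isogeny. Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be the matrix of its crystalline realization in bases of algebraic de Rham cohomology.
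\begin{enumerate}[(a)]
\item If $E_1$ and $E_2$ are not isogenous, then $1,a,b,c,d$ are linearly independent over $\Qb$.
\item If $E_1=E_2$ has no complex multiplication, the two bases agree, and $f\notin\Z$, then $1,a,b,c$ are linearly independent over $\Qb$.
\end{enumerate}
\end{thm}

Part (b) applies to the crystalline Frobenius of a non-CM curve over $\Q$ at every prime of good reduction. Part (a) has a consequence for $p$-adic values of $G$-functions.

\begin{cor}\label{hyp}
Let $p$ be odd. Let $\lambda_0,\lambda_1\in\Qb$ satisfy $|\lambda_0|=|1-\lambda_0|=1$ and $|\lambda_1-\lambda_0|<p^{-1/(p-1)}$, and suppose that the Legendre curves with these parameters are not isogenous. Let $y_1,y_2\in\Qb[[\lambda-\lambda_0]]$ be independent solutions of
$$\lambda(1-\lambda)y''+(1-2\lambda)y'-y/4=0 .$$
Then $1$ and the four $p$-adic values $y_i(\lambda_1)$, $y_i'(\lambda_1)$ are linearly independent over $\Qb$.
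\end{cor}

\begin{remark}
If the Picard number increases by exactly one under reduction, Theorem~\ref{main} determines all $\Qb$-linear relations among the periods of all divisors on $\bar X$. When $\cE=\Q$ and the Picard number of $X$ is odd, this happens at a density one set of places of a suitable field of definition \cite{Ch14}. For larger jumps we do not treat relations between different divisors with arbitrary algebraic coefficients. We prove nothing about algebraic independence.
\end{remark}

\subsection{Ingredients and organization}
Both theorems follow from a statement about Kuga--Satake varieties. The notation is explained in \S\ref{KS}.

\begin{thm}\label{key}
Let $A/\Qb$ be a Kuga--Satake variety of a Hodge structure $W$ of K3 type with transcendental part $T$, and suppose that $A$ has good reduction. Let $F\subset\Qb$ be a totally real number field and let $v\in\cS(\bar A)\otimes F$, where $\cS(\bar A)$ is the space of special endomorphisms. Assume that for some prime $\ell\ne p$ and some embedding $F\to\Q_\ell$,
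\begin{equation*}\tag{$\dagger$}
\text{the orbit of $v_\ell$ under every open subgroup of the Galois group spans $T_\ell$.}
\end{equation*}
Then $\langle\xi,v_{\dR}\rangle$ is transcendental for every non-zero $\xi\in T_{\dR}$.
\end{thm}

Here is the idea when $F=\Q$ and the period to be excluded is $0$. Add to $W$ a positive definite space $U$ of large dimension, with trivial Hodge structure. This replaces $A$ by a power $B$. The group $\Spin(\Q v\oplus U)$ acts by quasi-isogenies on $\bar B$, although it does not act on $B$. Its crystalline realization fixes the algebraic vector $\xi$. Thus its orbits, in the moduli space of abelian varieties with a basis of de Rham homology, lie in leaves of a foliation which is defined over $\Qb$ and has positive codimension in the relevant subvariety.

Now consider the abelian varieties obtained from $B$ by $\ell$-power isogenies attached to isotropic subspaces of $W_\ell\oplus U_\ell$. Their heights are linear in the length of the isogeny. An isotropic subspace which projects onto $W_\ell$ always meets $\Q_\ell v_\ell\oplus U_\ell$. Because of this, many of these varieties have isomorphic reductions and lie on a common $p$-adic leaf, and the same is true of their Galois conjugates. An auxiliary function which vanishes along the leaves at one length is therefore $p$-adically very small at most points of the next length, and so vanishes there too. Each step lengthens the isogeny in the direction of one conjugate of $v_\ell$, and $(\dagger)$ supplies all directions. In the end the function vanishes at half of the points of every length, which contradicts their equidistribution over $\C$.

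The extrapolation is modeled on the passage to division points in Baker's method \cite{Ba75}. Enlarging a quadratic space by a definite summand is a familiar device for orthogonal Shimura varieties (see \cite{MP15}). The action of automorphisms of the reduction on Hecke orbits was exploited by Chai \cite{Ch95}. The deduction of equidistribution from decay of matrix coefficients is standard (see \cite{COU01}).

Section 2 collects what we need on Kuga--Satake varieties, frames, heights, $p$-adic power series and spin groups. Section 3 proves Theorem~\ref{key}. Section 4 verifies $(\dagger)$ and proves the remaining statements.

\medskip
\begin{center}\textbf{Conventions for fields and heights}\end{center}

The absolute value of $\C_p$ is $|\cdot|$, with $|p|=1/p$. A bar over a variety denotes its reduction to $\overline{\F}_p$. Compact groups carry their Haar probability measures. The letters $C$ and $c$ denote positive constants which may change from line to line.

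The absolute logarithmic height is $h$. For $\beta\in\Qb^\times$, the equality $h(\beta)=h(1/\beta)$ gives Liouville's inequality in the form
\begin{equation}\label{liou}
h(\beta)\ \ge\ \int_{\Gal(\Qb/\Q)}\log^+|\sigma\beta|^{-1}\,d\sigma .
\end{equation}
On a quasi-projective variety over $\Qb$ we use the height given by a fixed immersion into projective space. Any morphism $f$ satisfies $h(f(x))\le C(h(x)+1)$.

\section{Preliminaries}

\subsection{Kuga--Satake varieties}\label{KS}
A \emph{Hodge structure of K3 type} is a rational Hodge structure $W$ of types $(1,-1)$, $(0,0)$, $(-1,1)$ with $\dim W^{1,-1}=1$, together with a polarization $q(w)=\langle w,w\rangle$. We choose the sign so that $q$ is positive on real classes of type $(0,0)$. The \emph{transcendental part} $T$ is the orthogonal complement of the Hodge classes.

The Hodge structure lifts to $\GSpin(W)_\R$. Left multiplication then makes the Clifford algebra $\Cl(W)$ a Hodge structure of types $(-1,0)$, $(0,-1)$, with a polarization invariant under $\Spin(W)$ \cite{De72}. A \emph{Kuga--Satake variety} of $W$ is an abelian variety $A$ with $H_1(A(\C),\Q)=\Cl(W)$. Left multiplication embeds $W$ in $\End H_1(A(\C),\Q)$ as a Hodge substructure, and $ww'+w'w=2\langle w,w'\rangle$.

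Suppose $A$ is defined over $\Qb$. Hodge classes on abelian varieties are absolute Hodge \cite{De82}. Hence $T\subset W$ have de Rham realizations
$$T_{\dR}\subset W_{\dR}\subset\End H_1^{\dR}(A/\Qb),$$
and the Galois group of a large enough field of definition acts on $V_\ell A$ through $\GSpin(W)(\Q_\ell)$. It preserves $W_\ell=W\otimes\Q_\ell$ and $T_\ell=T\otimes\Q_\ell$. By Faltings \cite{Fa83}, every open subgroup acts semisimply on $T_\ell$, and its invariants lie in $(T\cap(\End A\otimes\Q))\otimes\Q_\ell=0$.

Suppose that $A$ has good reduction. An element of $\End\bar A\otimes\Q$ acts on $V_\ell A$ for $\ell\neq p$, and on $H_1^{\dR}(A)\otimes\C_p$ by \cite{BO83}. It is \emph{special} if these realizations lie in $W_\ell$ and $W_{\dR}\otimes\C_p$. The special elements form a $\Q$-vector space $\cS(\bar A)$, which contains the Hodge classes of $W$. For $v,v'\in\cS(\bar A)$, the endomorphism $vv'+v'v$ acts as a scalar and has rational trace. So $\langle v,v'\rangle$ is the same rational number in all realizations.

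For $v\in\cS(\bar A)\otimes F$, we define $v_{\dR}$ using $F\subset\C_p$, and $v_\ell$ using a chosen embedding $F\to\Q_\ell$.

\subsection{The frame bundle}\label{frames}
Let $d\ge3$ be prime to $p$. Let $\cA$ be the moduli scheme over $\Z[1/d]$ of principally polarized abelian varieties of dimension $g$ with level $d$ structure. Let $(\cH,\nabla)$ be the de Rham homology of the universal family. Let $\cP\to\cA$ be the scheme of \emph{frames}: symplectic bases $\mathbf e$ of $\cH$ whose first $g$ vectors span the Hodge subbundle. This morphism is affine, and the ample Hodge line bundle of $\cA_\Q$ becomes trivial on $\cP_\Q$. Hence $\cP_\Q$ is quasi-affine.

On $\cP$ write $\nabla\mathbf e=\mathbf e\,\vartheta$, where $\vartheta$ is a $1$-form with values in $\fsp_{2g}$. It identifies the vertical tangent vectors with the Siegel parabolic subalgebra, and it induces the Kodaira--Spencer isomorphism on the quotient. So for each $Y\in\fsp_{2g}$ there is a unique vector field $D_Y$ with $\vartheta(D_Y)=Y$. Since $\nabla$ is flat, $[D_Y,D_{Y'}]=D_{[Y,Y']}$. These fields generalize Ramanujan's differential equations; see \cite{Fo18}.

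Let $\fj$ be a Lie subalgebra of $\fsp_{2g}(\Qb)$. A function $\Psi$ \emph{vanishes to order $s$ along $\fj$} at $x$ if
$$D_{Y_1}\cdots D_{Y_\nu}\Psi(x)=0\qquad\text{for all $0\le\nu<s$ and all $Y_1,\dots,Y_\nu\in\fj$.}$$
It suffices to use ordered monomials in a basis of $\fj$. This amounts to at most $s^{\dim\fj}$ linear conditions.

Let $O$ be the ring of integers of a finite extension of $\Q_p$. The ideal $p^2O$ has topologically nilpotent divided powers. Let $x=(B,\mathbf e)\in\cP(O)$, and let $u\in\Sp_{2g}(O)$ be congruent to $1$ modulo $p^2$. By the theorems of Serre--Tate and Grothendieck--Messing \cite{Me72}, there is a unique point $x\cdot u\in\cP(O)$ with the following two properties. Its polarized abelian scheme with level structure is congruent to $B$ modulo $p^2$. Its frame corresponds to $\mathbf eu$ under the resulting crystalline isomorphism. This defines a right action.

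\begin{lem}\label{taylor}
If $Y\in p^2\fsp_{2g}(O)$ and $\Psi$ is a regular function on $\cP_O$, then
$$\Psi(x\cdot\exp Y)=\sum_{\nu\ge0}\frac{D_Y^\nu\Psi(x)}{\nu!}.$$
\end{lem}

\begin{proof}
On an affine open set containing $x$, the map $\Psi\mapsto\sum t^\nu D_Y^\nu\Psi(x)/\nu!$ is a ring homomorphism to the ring $O\langle t\rangle$ of restricted power series. It defines an integral curve $x(t)$ of $D_Y$ which is constant modulo $p^2$. The frame of $x(t)$ satisfies $\nabla_{d/dt}\mathbf e(t)=\mathbf e(t)Y$. So $\mathbf e(t)\exp(-tY)$ is horizontal, and therefore it is the crystalline transport of $\mathbf e$. Thus $x(1)=x\cdot\exp Y$.
\end{proof}

\subsection{Heights}\label{heights}
Fix $x=(B,\mathbf e)\in\cP(\Qb)$ and a prime $\ell\nmid d$, and put $\Lambda_0=T_\ell B$. A self-dual lattice $\Lambda\subset V_\ell B$ determines a principally polarized abelian variety $B_\Lambda$ with an $\ell$-power quasi-isogeny to $B$. Transporting the level structure and the frame gives a point $x(\Lambda)\in\cP(\Qb)$.

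\begin{lem}\label{chain}
Fix $a\ge1$. If $\Lambda_0,\Lambda_1,\dots,\Lambda_j$ are self-dual lattices with $\ell^a\Lambda_\nu\subset\Lambda_{\nu+1}$ for all $\nu<j$, then $h(x(\Lambda_j))\le C(j+1)$.
\end{lem}

\begin{proof}
The variety $B_{\Lambda_j}$ is linked to $B$ by an isogeny of degree at most $e^{Cj}$. By \cite{Fa83}, its Faltings height, and hence its height as a point of $\cA$, is at most $C(j+1)$. It remains to bound the frame.

Let $\mathcal T$ parametrize pairs of points of $\cA_\Q$ together with a quasi-isogeny $\phi$ which respects polarizations and level structures, and for which $\ell^a\phi$ is an isogeny. Both projections $\pi_1,\pi_2\colon\mathcal T\to\cA_\Q$ are finite \'etale. Choose smooth projective compactifications of $\cA_\Q$ and $\mathcal T$, with normal crossing boundaries, to which both projections extend.

Since $d\ge3$, the local monodromy is unipotent. Deligne's canonical extension $\overline\cH$ therefore commutes with these pullbacks \cite{De70}. So the horizontal isomorphism induced by $\phi$ extends to an isomorphism $\pi_1^*\overline\cH\cong\pi_2^*\overline\cH$ on a projective variety.

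Give $\overline\cH$ norms at all places, by means of an integral model and a continuous hermitian metric. The isomorphism just obtained changes logarithmic norms above a place $\mathsf v$ of $\Q$ by at most a constant $C_{\mathsf v}$, and $C_{\mathsf v}=0$ for almost all $\mathsf v$. After enlarging finitely many of these constants, the vectors in the frame of $x(\Lambda_j)$ have logarithmic norm at most $(j+1)C_{\mathsf v}$ at each place above $\mathsf v$. This bounds the height of $x(\Lambda_j)$ in the total space of $\overline\cH^{\oplus2g}$, in which $\cP_\Q$ is locally closed.
\end{proof}

\begin{lem}\label{deriv}
Fix regular functions $f_1,\dots,f_N$ and finitely many vector fields on $\cP_{\Qb}$. Let $L\ge2$, and let $D$ be a product of fewer than $L$ of these fields. For $y\in\cP(\Qb)$, the point of affine space with coordinates
$$D(f_1^{\alpha_1}\cdots f_N^{\alpha_N})(y),\qquad 0\le\alpha_i\le L,$$
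has height at most $CL(h(y)+\log L)$.
\end{lem}

\begin{proof}
Cover $\cP_{\Qb}$ by finitely many affine open sets. On each, choose generators of the coordinate ring which include the $f_i$. The vector fields send generators to fixed polynomials in the generators. By the Leibniz rule, each function in the statement is then a polynomial of degree at most $CL$ in the generators. Its coefficients lie in a fixed number field, have a common denominator at most $C^L$, and have all conjugates bounded by $(CL)^L$. The estimate follows by evaluating at $y$.
\end{proof}

\subsection{A $p$-adic Schwarz lemma}
The argument below adapts Oesterl\'e's count of zeros modulo $p^m$ \cite{Oe82} to zeros with multiplicity.

\begin{lem}\label{schwarz}
Let $\varphi=\sum c_\alpha t^\alpha\in\C_p[[t_1,\dots,t_r]]$ satisfy $|c_\alpha|\le p^{-|\alpha|}$. Suppose that at least $\theta p^{mr}$ of the classes of $\Z_p^r$ modulo $p^m$ contain a zero of $\varphi$ of order at least $s$. Then $|\varphi(0)|\le p^{-\theta sp^m}$.
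\end{lem}

\begin{proof}
We may assume $\varphi\ne0$. For a non-zero restricted power series $\psi$, divide by a coefficient of largest absolute value and reduce. This gives a polynomial $\bar\psi$, whose degree we call $\delta(\psi)$. The degree is unchanged by translations in $\Z_p^r$.

Let $a\in\Z_p^r$, and let $\mu$ be the multiplicity of $\bar\psi$ at $\bar a$. After normalizing $\psi$, the series $\psi(a+pt)$ has a coefficient of degree $\mu$ and absolute value $p^{-\mu}$, and all its coefficients of higher degree are smaller. Thus $\delta(\psi(a+pt))\le\mu$.

The multiplicities of $\bar\psi$ at the points of $\F_p^r$ sum to at most $\delta(\psi)p^{r-1}$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS13}. Induction on $m$ gives
$$\sum_{a\bmod p^m}\delta\bigl(\varphi(a+p^mt)\bigr)\le\delta(\varphi)\,p^{m(r-1)} .$$
A class containing a zero of order $s$ contributes at least $s$ to the sum. Hence $\delta(\varphi)\ge\theta sp^m$. Some coefficient of degree $\delta(\varphi)$ has maximal absolute value, so $|\varphi(0)|\le p^{-\delta(\varphi)}$.
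\end{proof}

\subsection{Cosets in a spin group}
We use the following case of a theorem of Oh \cite[Theorem 1.1]{Oh02}. Let $R$ be the group of $\Q_\ell$-points of a simply connected, almost simple linear group of $\Q_\ell$-rank at least $2$, and let $R'$ be a compact open subgroup. There are $C,c>0$ such that
\begin{equation}\label{oh}
|(u\phi,\phi)|\le C\|u\|^{-c}\|\phi\|^2\qquad(u\in R)
\end{equation}
for every $R'$-fixed vector $\phi$ in every unitary representation of $R$ without non-zero invariant vectors.

Let $V=W_1\perp U$ be a non-degenerate quadratic space over $\Q_\ell$. Let $w_1,\dots,w_n$ be anisotropic vectors forming a basis of $W_1$, and suppose $\dim U\ge2n+8$. Put
$$G=\Spin(V)(\Q_\ell),\qquad R_i=\Spin(\Q_\ell w_i\oplus U)(\Q_\ell),$$
and let $G_0\subset G$ be a compact open subgroup.

\begin{prop}\label{local}
There are commuting elements $b_1,\dots,b_n\in G$ and a compact open subgroup $\Omega\subset G$ with the following properties. Extend the $b_i$ periodically and put $a_j=b_1\cdots b_j$. Then $a_j\to\infty$ in $G$. If $j\ge C$, $i\equiv j+1\pmod n$ and $k\in\Omega$, there are an element $r_k$ in a fixed compact subset of $R_i$ and a compact subgroup $S\subset R_i$ such that:
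\begin{enumerate}[(i)]
\item $ka_{j+1}G_0=r_kka_jG_0$;
\item $S$ fixes the coset $ka_jG_0$;
\item if $R'\subset R_i$ is compact open and $\phi$ is as in \eqref{oh}, then
$$\Bigl\|\int_Su\phi\,du\Bigr\|\le Ce^{-cj}\|\phi\|,$$
where $C$ and $c$ depend on $R'$ but not on $j$, $k$ or the representation.
\end{enumerate}
\end{prop}

\begin{proof}
The Witt index of $U$ is at least $n+2$, so each $R_i$ has rank at least $2$. Choose mutually orthogonal hyperbolic pairs $(f_i,f_i')$ in $U$ for $1\le i\le n$, and set
$$e_i=w_i+f_i'-\tfrac12\sum_\nu\langle w_i,w_\nu\rangle f_\nu .$$
The pairs $(e_i,f_i)$ are again hyperbolic and mutually orthogonal, and $e_i,f_i\in\Q_\ell w_i\oplus U$. Let $M$ be the span of the $e_i$, so that $V=M\oplus U$. Let $M_0$ be the orthogonal complement of all the $e_i$ and $f_i$.

Choose $b_i$ in the spin group of the plane $\langle e_i,f_i\rangle$ with $b_ie_i=\ell^{-2}e_i$ and $b_if_i=\ell^2f_i$. The $b_i$ commute, $b_i\in R_i$, and $a_j\to\infty$.

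Identify $\Lie G$ with $\bigwedge^2V$. The stabilizer $P$ of $M$ has Lie algebra $M\wedge V+\bigwedge^2M_0$. Put $b=b_1\cdots b_n$. Conjugation by $b^{-1}$ acts on $\Lie P$ with eigenvalues $1,\ell^2,\ell^4$, and $a_jb^{-\lfloor j/n\rfloor}$ takes finitely many values. So there is a compact neighborhood $P^\circ$ of $1$ in $P$ with
\begin{equation}\label{contract}
a_j^{-1}P^\circ a_j\subset G_0\qquad\text{for all $j\ge0$.}
\end{equation}

Let $Z_i$ be the spin group of $\langle e_i,f_i\rangle^\perp$. It commutes with $b_i$. We have $e_i\wedge V\subset\Lie P$ and
$$f_i\wedge V=f_i\wedge U+f_i\wedge M\subset\Lie R_i+\Lie P .$$
Hence $\Lie G=\Lie R_i+\Lie Z_i+\Lie P$. Fix compact open subgroups $R_i^\circ\subset R_i$ and $Z_i^\circ\subset Z_i$. By the submersion theorem, there is a compact open subgroup $\Omega$ contained in $R_i^\circ Z_i^\circ P^\circ$ for every $i$.

Write $k=r_0z\pi$ accordingly. By \eqref{contract},
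$$ka_jG_0=r_0za_jG_0,\qquad ka_{j+1}G_0=r_0b_iza_jG_0 .$$
So (i) holds with $r_k=r_0b_ir_0^{-1}$.

Fix a norm on $V$. Since $\dim U>2n$, there is $y\in U\cap zM_0$ of norm $1$. It is orthogonal to $e_i=ze_i$. In the Clifford algebra, $u(t)=1+te_iy$ is therefore a one-parameter subgroup of $R_i$. Put $m=\lfloor j/n\rfloor$. As $a_j$ acts trivially on $M_0$,
$$(za_j)^{-1}u(t)(za_j)=1+t\ell^{2m}e_iy',$$
where $y'\in M_0$ is the image of $y$ under $z^{-1}$ and is bounded. For large $j$ this element lies in $G_0$ whenever $t\in\ell^{-m}\Z_\ell$. Thus (ii) holds with $S=r_0u(\ell^{-m}\Z_\ell)r_0^{-1}$.

Since $e_i\notin U$, the product $e_iy$ is bounded away from $0$. So $\|r_0u(t)r_0^{-1}\|\ge c|t|_\ell$. Averaging over $S$ is an orthogonal projection, and hence
$$\Bigl\|\int_Su\phi\,du\Bigr\|^2=\int_S(u\phi,\phi)\,du .$$
The elements with $|t|_\ell\le\ell^{m/2}$ have measure at most $\ell^{-m/2}$. Applying \eqref{oh} to the others gives (iii).
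\end{proof}

\section{Periods of special endomorphisms}

In this section we prove Theorem~\ref{key}. Suppose, to obtain a contradiction, that $\langle\xi,v_{\dR}\rangle=\alpha\in\Qb$ for some non-zero $\xi\in T_{\dR}$.

\subsection{Enlarging the quadratic space}
Put $n=\dim T+1$. Let $U_0$ be a positive definite rational quadratic space of dimension $2n+9$ with trivial Hodge structure, and put $V=W\perp U_0$. The algebra $\Cl(V)$ is free as a left $\Cl(W)$-module. So a power $A'$ of $A$ is a Kuga--Satake variety of $V$, and $\cS(\bar A)\subset\cS(\bar A')$.

Choose a non-zero $u_0\in U_0$ such that $w=v+u_0$ has $q(w)\ne0$. Put
$$W_1=T\oplus\Q u_0,\qquad U=W_1^\perp,\qquad \xi'=\xi-\frac{\alpha}{q(u_0)}\,u_0 .$$
Then $U$ consists of Hodge classes and $\dim U\ge2n+8$. Since $v_\ell\in T_\ell$, the element $w$ is orthogonal to $U$. The non-zero vector $\xi'\in V_{\dR}$ is orthogonal to $w_{\dR}$ and to $U$.

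The orbit of $w_\ell$ under any small open subgroup of the Galois group spans $W_1\otimes\Q_\ell$. Indeed, the differences $\sigma w_\ell-w_\ell=\sigma v_\ell-v_\ell$ span a subrepresentation of $T_\ell$. By $(\dagger)$ the action on the quotient is trivial, so the quotient is zero by \S\ref{KS}.

Give $\Cl(V)\otimes F$ the trace of the $F$-bilinear extension of the polarization. This is again a polarization, because $F$ is totally real. A self-dual lattice in it defines a principally polarized abelian variety $B$ over $\Qb$. It is isogenous to a power of $A$ and so has good reduction. Let $g=\dim B$. The group
$$\bG=\Res_{F/\Q}\Spin(V\otimes F)$$
acts faithfully on $H_1(B(\C),\Q)$ and preserves the polarization. Put $N=\dim\bG$.

The field $F$, the element $w$ and the space $U$ all lie in $\End\bar B\otimes\Q$, where they satisfy the Clifford relations. Hence
$$\bR=\Res_{F/\Q}\Spin\bigl(Fw\oplus(U\otimes F)\bigr)$$
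is a group of quasi-isogenies of $\bar B$. It acts on $V_\ell B$ through $\bG$, so it preserves the polarization. By positivity of the Rosati involution, $\bR(\R)$ is compact. Put $r=\dim\bR$.

Choose $d\ge3$ prime to $p\ell$, a level $d$ structure on $B$, and a frame $\mathbf e$ over $\Qb$ which is integral at our $p$-adic place. As in \S\ref{heights}, we obtain points $x(\Lambda)\in\cP(\Qb)$. They are all integral at that place, since $\ell\ne p$. Write $\kappa(\gamma)$ for the matrix, in the frame $\mathbf e$, of the crystalline realization of $\gamma\in\End\bar B\otimes\Q_p$.

The space $H_1^{\dR}(B)$ is a direct sum of copies of $H_1^{\dR}(A')$, indexed by the embeddings $F\to\Qb$. Let $\mathfrak g\subset\fsp_{2g}(\Qb)$ be the corresponding sum of copies of $\mathfrak{so}(V_{\dR})$. It has dimension $N$. Let $\fj\subset\mathfrak g$ be the subalgebra of elements whose component at the given embedding $F\subset\Qb$ kills $\xi'$. Then
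\begin{equation}\label{proper}
\dim\fj\le N-1,\qquad\kappa(\Lie\bR\otimes\Q_p)\subset\fj\otimes\C_p .
\end{equation}
The existence of such a subalgebra over $\Qb$ is our only use of the assumption that $\alpha$ is algebraic.

Fix a basis of $\fj$ consisting of matrices of algebraic integers. Let $K$ be a number field over which this basis and the point $x(\Lambda_0)$ are defined.

\subsection{Two actions on lattices}
The embedding $F\to\Q_\ell$ determines direct factors
$$G=\Spin(V)(\Q_\ell),\qquad R=\Spin\bigl(\Q_\ell w_\ell\oplus(U\otimes\Q_\ell)\bigr)(\Q_\ell)$$
of $\bG(\Q_\ell)$ and $\bR(\Q_\ell)$, with $R\subset G$. They act on one summand of $V_\ell B$ and trivially on its complement. Let $G_0\subset G$ be the stabilizer of $\Lambda_0=T_\ell B$. From now on, a \emph{lattice} means an element of $G\Lambda_0=G/G_0$.

The map $\mathbb G_m\times\Spin(W)\to\GSpin(W)$ is a local isomorphism on $\Q_\ell$-points. After enlarging $K$, each $\sigma\in\Gal_K$ therefore acts on $V_\ell B$ as $\rho(\sigma)\sigma'$. Here $\rho\colon\Gal_K\to G$ is a continuous homomorphism whose image fixes $U$, and $\sigma'$ commutes with $G$ and preserves $\Lambda_0$. So for every lattice $\Lambda$,
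\begin{equation}\label{galois}
\sigma\bigl(x(\Lambda)\bigr)=x\bigl(\rho(\sigma)\Lambda\bigr).
\end{equation}

The second action comes from the reduction. Let $O$ be the ring of integers of a finite extension of $\Q_p$ containing $K$, such that all endomorphisms of $\bar B$ are defined over its residue field. Put $\mathcal O=\End\bar B\otimes\Z_p$. For an integer $e\ge2$, set $\fr=(\Lie\bR\otimes\Q_p)\cap p^e\mathcal O$. We take $e$ so large that the following hold.
\begin{itemize}
\item Every element of $p^e\End\bar B$ lifts to $B\otimes O/p^2$. This is possible by Drinfeld's rigidity lemma \cite[\S1.1]{Ka81}.
\item $\kappa(p^e\mathcal O)\subset p^3M_{2g}(O)$.
\item $\exp(p^m\fr)=\bR(\Q_p)\cap(1+p^{e+m}\mathcal O)$ for all $m\ge0$.
\end{itemize}

Let $\Gamma(m)$ be the group of $\gamma\in\bR(\Q)$ which lie in $\exp(p^m\fr)$, preserve the Tate modules at all primes other than $p$ and $\ell$, fix the level structure, and whose component at $\ell$ complementary to $R$ preserves $\Lambda_0$. Put $\Gamma=\Gamma(0)$. This group is torsion-free. Since $\bR(\R)$ is compact, it is discrete and cocompact in $R$. Since $R$ is not compact, it is dense in $\exp\fr$ by strong approximation \cite[Theorem 7.12]{PR94}. The logarithm is an isometry on $1+p^e\mathcal O$, so it induces a bijection
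\begin{equation}\label{cosets}
\Gamma/\Gamma(m)\longrightarrow\fr/p^m\fr .
\end{equation}

\begin{prop}\label{small}
Let $\Psi$ be a regular function on $\cP_O$ and $\Lambda$ a lattice. Suppose that a proportion at least $\theta$ of the cosets of $\Gamma(m)$ in $\Gamma$ contain an element $\gamma$ such that $\Psi$ vanishes to order $s$ along $\fj$ at $x(\gamma\Lambda)$. Then
$$|\Psi(x(\Lambda))|\le p^{-\theta sp^m}.$$
\end{prop}

\begin{proof}
Each $\gamma\in\Gamma$ lifts to an $\ell$-power quasi-isogeny of $B\otimes O/p^2$. Over a finite extension of $O$, it gives a quasi-isogeny $B_\Lambda\to B_{\gamma\Lambda}$ modulo $p^2$. This is bijective on $\ell$-adic Tate modules, so it is an isomorphism. It respects polarizations and level structures, and it pulls the frame $\mathbf e$ back to $\mathbf e\,\kappa(\gamma)^{-1}$. By the definition of the action in \S\ref{frames},
\begin{equation}\label{move}
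x(\gamma\Lambda)=x(\Lambda)\cdot\kappa(\gamma)^{-1}.
\end{equation}

Identify $\fr$ with $\Z_p^r$, and put $\varphi(Y)=\Psi\bigl(x(\Lambda)\cdot\exp(-\kappa Y)\bigr)$. By Lemma~\ref{taylor}, this is a power series whose coefficients of degree $\nu$ have absolute value at most $|p^{3\nu}/\nu!|\le p^{-\nu}$.

Let $\gamma$ be as in the statement. The map $Y\mapsto Y'=\log(\gamma\exp(-Y))\in\fr$ is analytic and vanishes at $Y=\log\gamma$. By \eqref{move} and Lemma~\ref{taylor},
$$\varphi(Y)=\sum_\nu\frac{D_{\kappa Y'}^\nu\Psi(x(\gamma\Lambda))}{\nu!}.$$
By \eqref{proper}, the terms with $\nu<s$ vanish. So $\varphi$ has a zero of order at least $s$ at $\log\gamma$. Now apply \eqref{cosets} and Lemma~\ref{schwarz}.
\end{proof}

\subsection{Distribution of lattices}
Choose $\sigma_1,\dots,\sigma_n\in\Gal_K$ such that the vectors $w_i=g_iw_\ell$, where $g_i=\rho(\sigma_i)$, form a basis of $W_1\otimes\Q_\ell$. Apply Proposition~\ref{local} to this basis, obtaining $\Omega$ and the $a_j$. We have $R_i=g_iRg_i^{-1}$. Put
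$$\Gamma_i=g_i\Gamma g_i^{-1},\qquad\Gamma_i(m)=g_i\Gamma(m)g_i^{-1}.$$
Let $\mu_j$ be the uniform probability measure on the finite set $\Omega a_j\Lambda_0$.

For $k\in\Omega$, consecutive terms of the sequence $\Lambda_0,\ k\Lambda_0,\ ka_1\Lambda_0,\ \dots,\ ka_j\Lambda_0$ are in bounded relative position. So Lemma~\ref{chain} gives
\begin{equation}\label{ht}
h(x(\Lambda))\le Cj\qquad(\Lambda\in\Omega a_j\Lambda_0,\ j\ge1).
\end{equation}
These lattices lie between $\ell^{Cj}\Lambda_0$ and $\ell^{-Cj}\Lambda_0$. Hence there are at most $e^{Cj}$ of them, and the points $x(\Lambda)$ are all defined over one number field of degree at most $e^{Cj}$.

The next proposition compares two consecutive lengths.

\begin{prop}\label{transfer}
Let $\cZ$ be any set of lattices. Let $i\equiv j+1\pmod n$ and $p^m\le pj^6$. For a lattice $\Lambda$, let $\theta(\Lambda)$ be the proportion of cosets of $\Gamma_i(m)$ in $\Gamma_i$ which contain an element $\gamma$ with $\gamma\Lambda\in\cZ$. If $j$ exceeds a constant independent of $\cZ$ and $m$, then
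$$\int\theta\,d\mu_{j+1}\ \ge\ \mu_j(\cZ)-j^{-2}.$$
\end{prop}

\begin{proof}
Let $\mu$ be the invariant probability measure on $\mathcal X=\Gamma_i(m)\backslash R_i$, and put $R^1=R_i\cap\Omega$. Fix $k\in\Omega$, and put $\Lambda=ka_j\Lambda_0$ and $\Lambda'=ka_{j+1}\Lambda_0$. By Proposition~\ref{local}, $\Lambda'=r_k\Lambda$ and $S$ fixes $\Lambda$. So the set
$$\mathcal B=\{\Gamma_i(m)u\in\mathcal X:\ \Gamma_i(m)u\Lambda\cap\cZ=\emptyset\}$$
is invariant under right translation by $S$.

Let $\mathcal Y_1$ and $\mathcal Y_2$ be the images in $\mathcal X$ of $R^1$ and of $\Gamma_iR^1r_k$. Since $r_k$ stays in a compact set, both are right invariant under a compact open subgroup independent of $j$, $k$ and $m$. Both have measure at least $cp^{-mr}$.

The orthogonal complement of the constants in $L^2(\mathcal X)$ has no invariant vectors. Apply Proposition~\ref{local}(iii) to $1_{\mathcal Y_\nu}-\mu(\mathcal Y_\nu)$, and pair the result with the $S$-invariant function $1_{\mathcal B}$. This gives
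\begin{equation}\label{mix}
\left|\frac{\mu(\mathcal B\cap\mathcal Y_\nu)}{\mu(\mathcal Y_\nu)}-\mu(\mathcal B)\right|\le Ce^{-cj}p^{mr/2}\le\frac1{2j^2}\qquad(\nu=1,2)
\end{equation}
for large $j$.

Since $\Gamma_i$ is discrete and torsion-free, it meets $R^1$ trivially. So $R^1$ maps bijectively to $\mathcal Y_1$, and $(\Gamma_i/\Gamma_i(m))\times R^1$ maps bijectively to $\mathcal Y_2$. For $\nu=1$, the quotient in \eqref{mix} is at most the proportion of $u\in R^1$ with $u\Lambda\notin\cZ$. For $\nu=2$, it equals the average of $1-\theta(u\Lambda')$ over $u\in R^1$. Therefore
$$\int_{R^1}\theta(uka_{j+1}\Lambda_0)\,du\ \ge\ \int_{R^1}1_{\cZ}(uka_j\Lambda_0)\,du-j^{-2}.$$
Integrate over $k\in\Omega$, and use $R^1\subset\Omega$.
\end{proof}

The following proposition takes the place of a zero estimate.

\begin{prop}\label{zero}
There are regular functions $f_1,\dots,f_N$ on $\cP$ such that, for every non-zero polynomial $\Phi$ in $N$ variables,
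$$\lim_{j\to\infty}\mu_j\bigl\{\Lambda:\ \Phi(f_1,\dots,f_N)(x(\Lambda))=0\bigr\}=0 .$$
\end{prop}

\begin{proof}
For $(u,a)\in\bG(\R)\times G$, define $x(u,a)\in\cP(\C)$ as follows. Take the integral homology, polarization and level structure of $B_{a\Lambda_0}$, and apply $u$ to the Hodge structure and to the frame, regarded as a basis of $H_1(B(\C),\C)$. Then $x(1,a)=x(a\Lambda_0)$.

Let $\Gamma_{\bG}$ consist of the elements of $\bG(\Q)$ whose finite adelic component complementary to $G$ preserves the Tate modules and the level structure of $B$. It is a lattice in $\bG(\R)\times G$, and $x(u,a)$ depends only on the image of $(u,a)$ in
$$\mathcal X=\Gamma_{\bG}\backslash(\bG(\R)\times G).$$
Neither factor is compact. By strong approximation, $\Gamma_{\bG}$ has dense image in each of them.

The map $u\mapsto x(u,1)$ is real-analytic. It extends to a holomorphic immersion near $1\in\bG(\C)$, since $u$ can be read off from the frame in a flat trivialization of $\cH$. As $\cP_\Q$ is quasi-affine, there are regular functions $f_1,\dots,f_N$ on it whose pullbacks are local coordinates at $1$. After multiplying them by an integer, they are regular on $\cP$.

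For $\Phi\ne0$, the function $u\mapsto\Phi(f)(x(u,1))$ is then not identically zero on the connected group $\bG(\R)$. Since $G=\Gamma_{\bG}G_0$, the zero set of $\Phi(f)\circ x$ in $\mathcal X$ is closed and has measure zero. It therefore suffices to show that the points $(1,ka_j)$, $k\in\Omega$, become equidistributed in $\mathcal X$.

Let $\phi$ be continuous with compact support on $\mathcal X$, and let $\varepsilon>0$. By uniform continuity, there is a compact neighborhood $\mathcal U$ of $1$ in $\bG(\R)$, independent of $j$, such that the averages of $\phi$ over $\{1\}\times\Omega a_j$ and over $\mathcal U\times\Omega a_j$ differ by at most $\varepsilon$. The second average is a matrix coefficient of $a_j$ on $L^2(\mathcal X)$. The $G$-invariant functions are constant, because $\Gamma_{\bG}$ is dense in $\bG(\R)$. By the Howe--Moore theorem \cite{HM79}, this average tends to the mean of $\phi$.
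\end{proof}

\subsection{Proof of Theorem~\ref{key}}
\begin{proof}
Let $j_0$ be a large integer. All constants below are independent of $j_0$.

\emph{The auxiliary function.} Put $L=\lceil e^{C_1j_0}\rceil$, where $C_1$ is a large constant. We look for a non-zero polynomial $\Phi$ with integer coefficients, of degree at most $L$ in each variable, such that
$$\Psi=\Phi(f_1,\dots,f_N)$$
vanishes to order $L$ along $\fj$ at $x(\Lambda)$ for every $\Lambda\in\Omega a_{j_0}\Lambda_0$.

By \eqref{proper}, this is a system of at most $e^{Cj_0}L^{N-1}$ linear equations over a number field of degree at most $e^{Cj_0}$. For large $C_1$, the number $(L+1)^N$ of unknowns is more than twice the product of these two bounds. By \eqref{ht} and Lemma~\ref{deriv}, each equation has height at most $CLj_0$. The relative form of Siegel's lemma \cite[Theorem 2.9.19]{BG06} gives a non-zero solution in integers of absolute value at most $e^{CLj_0}$.

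Now let $j\ge j_0$ and $\Lambda\in\Omega a_{j+1}\Lambda_0$. Let $D$ be a product of fewer than $L$ of the vector fields attached to our basis of $\fj$. By \eqref{ht} and Lemma~\ref{deriv} again,
\begin{equation}\label{upper}
h\bigl(D\Psi(x(\Lambda))\bigr)\le CLj .
\end{equation}

\emph{Extrapolation.} Define
$$L_{j_0}=L,\qquad L_{j+1}=L_j-\lfloor L/j^2\rfloor .$$
Then $L_j\ge L/2$ for all $j\ge j_0$. Let $\cZ_j$ be the set of all lattices $\Lambda$ such that $\Psi$ vanishes to order $L_j$ along $\fj$ at $x(\Lambda)$. By \eqref{galois}, this set is stable under $\rho(\Gal_K)$. We claim that
\begin{equation}\label{step}
\mu_{j+1}(\cZ_{j+1})\ge\mu_j(\cZ_j)-2j^{-2}\qquad(j\ge j_0).
\end{equation}

Choose $m$ with $j^6\le p^m<pj^6$. Let $i$ and $\theta$ be as in Proposition~\ref{transfer}, with $\cZ=\cZ_j$. The group $\Delta=\rho^{-1}(\Omega)$ is open in $\Gal_K$ and preserves $\mu_{j+1}$. Put
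$$\bar\theta(\Lambda)=\int_\Delta\theta(\rho(\sigma)\Lambda)\,d\sigma .$$
Then $0\le\bar\theta\le1$, and $\int\bar\theta\,d\mu_{j+1}\ge\mu_j(\cZ_j)-j^{-2}$. So the set where $\bar\theta\ge j^{-2}$ has $\mu_{j+1}$-measure at least $\mu_j(\cZ_j)-2j^{-2}$. To prove \eqref{step}, we show that every $\Lambda\in\Omega a_{j+1}\Lambda_0$ in this set belongs to $\cZ_{j+1}$.

Let $D$ be a product of fewer than $L_{j+1}$ basis fields, and put $\beta=D\Psi(x(\Lambda))$. The function $D\Psi$ is defined over $K$ and is regular on $\cP_O$. At the points attached to $\cZ_j$, it vanishes along $\fj$ to order
$$s=L_j-L_{j+1}+1\ge L/j^2 .$$
For $\sigma\in\Delta$, equation \eqref{galois} gives
$$\sigma_i^{-1}\sigma\beta=D\Psi\bigl(x(g_i^{-1}\rho(\sigma)\Lambda)\bigr).$$
Since $g_i\cZ_j=\cZ_j$, a proportion $\theta(\rho(\sigma)\Lambda)$ of the cosets of $\Gamma(m)$ in $\Gamma$ contain an element which carries $g_i^{-1}\rho(\sigma)\Lambda$ into $\cZ_j$. By Proposition~\ref{small},
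$$|\sigma_i^{-1}\sigma\beta|\le p^{-\theta(\rho(\sigma)\Lambda)sp^m}.$$
The coset $\sigma_i^{-1}\Delta$ has a fixed positive measure in $\Gal(\Qb/\Q)$. If $\beta\ne0$, then \eqref{liou} gives
$$h(\beta)\ge c\,\bar\theta(\Lambda)\,s\,p^m\ge cLj^2 .$$
For large $j_0$ this contradicts \eqref{upper}. Hence $\beta=0$, and \eqref{step} follows.

\emph{Conclusion.} By construction $\mu_{j_0}(\cZ_{j_0})=1$. Summing \eqref{step}, we get $\mu_j(\cZ_j)\ge1/2$ for all $j\ge j_0$. But $\Psi(x(\Lambda))=0$ for every $\Lambda\in\cZ_j$, which contradicts Proposition~\ref{zero}.
\end{proof}

\section{Periods of K3 surfaces and elliptic curves}

\subsection{The condition $(\dagger)$}
Let $W$, $T$ and $A$ be as in Theorem~\ref{key}, and let $\cE$ be the field of Hodge endomorphisms of $T$ \cite{Za83}.

When $\cE\ne\Q$, and only then, we use Milne's rationality conjecture, proved in the preprint \cite{OA26a}. It states that on an abelian variety over $\Qb$ with good reduction, the pairing of a Hodge class with a complementary product of divisor classes on the reduction is a rational number, the same in every $\ell$-adic realization with $\ell\ne p$.

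\begin{prop}\label{span}
Suppose that the Mumford--Tate conjecture holds for $T$ and that $\cE\otimes F$ is a field. Let $v\in\cS(\bar A)\otimes F$ be orthogonal to the Hodge classes of $W$, with $q(v)\ne0$. Then $(\dagger)$ holds for every $\ell\ne p$ and every embedding $F\to\Q_\ell$.
\end{prop}

\begin{proof}
Every small open subgroup of the Galois group acts semisimply on $T_\ell$, with commutant $\cE\otimes\Q_\ell=\prod_\lambda\cE_\lambda$. The corresponding summands $T_\lambda$ are thus irreducible and pairwise non-isomorphic. We must show that $v_\ell\in T_\ell$ has a non-zero component in each of them. If $\cE=\Q$, this follows from $q(v)\ne0$.

In general, extend $e\in\cE$ by zero on $T^\perp$. A polarization identifies $W$ with a direct summand of $H^2(A\times A,\Q(1))$, and it identifies special endomorphisms with rational divisor classes on $\bar A\times\bar A$. The bilinear form $\langle e\,\cdot,\cdot\rangle$ is a morphism of Hodge structures, so it is given by a Hodge class on $A^4$. By the rationality theorem, it takes rational values on $\cS(\bar A)$.

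Hence $e\mapsto\langle ev,v\rangle$ defines an $F$-linear form on $\cE\otimes F$. Write it as $e\mapsto\operatorname{Tr}(e\eta)$ with $\eta\in\cE\otimes F$. Its value at $1$ is $q(v)\ne0$. So $\eta\ne0$, and $\eta$ is invertible. Extending scalars along $F\to\Q_\ell$, we see that $e\mapsto\langle ev_\ell,v_\ell\rangle$ is non-zero on every $\cE_\lambda$. Therefore no component of $v_\ell$ vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\begin{proof}
Let $W$ be the primitive part of $H^2(X(\C),\Q(1))$, with the negative of the cup product. Its transcendental part is $T(X)$.

We use the integral Kuga--Satake construction of Madapusi Pera \cite[\S5, in particular Theorem 5.17]{MP15}, which applies because $p$ is odd. It provides a Kuga--Satake variety $A$ of $W$ over $\Qb$ with good reduction. It identifies $W_\ell$ and $W_{\dR}$ with the primitive $\ell$-adic and algebraic de Rham cohomology of $X$. It also identifies the divisor classes on $\bar X$ orthogonal to the polarization with special endomorphisms of $\bar A$, compatibly with their $\ell$-adic and crystalline realizations.

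Subtract from $v$ its orthogonal projection to $\NS(X)\otimes F$. This does not change $\langle\xi,v_{\dR}\rangle$. The new $v$ is non-zero and orthogonal to $\NS(X)$. By the Hodge index theorem, applied at a real embedding of $F$, we have $q(v)\ne0$.

The Mumford--Tate conjecture holds for K3 surfaces, by Tankeev and Andr\'e (see \cite{An96}). Choose a prime $\ell\ne p$ which splits in $F$. Proposition~\ref{span} gives $(\dagger)$, and Theorem~\ref{key} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{ell}}
\begin{proof}
Put $H_i=H_1(E_i(\C),\Q)$ and $W=\Hom(H_1,H_2)$. Let $q$ be the determinant with respect to the principal polarizations. Then $W$ is of K3 type.

An element $w\in W$ acts on $H=H_1\oplus H_2$ by $w$ on $H_1$ and by the adjoint of $w$ on $H_2$. The square of this operator is $q(w)$, and we obtain $\Cl(W)=\End H$. The Hodge structure of $H$ factors through $\GSpin(W)$, which is the group of pairs of automorphisms of $H_1$ and $H_2$ with equal determinants. Hence $(E_1\times E_2)^4$ is a Kuga--Satake variety of $W$.

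The isogeny $f$ and its dual define a special endomorphism of norm $\deg f$. The Mumford--Tate conjecture is known for products of elliptic curves (see \cite{Lo16}).

In case (a), $W$ has no non-zero Hodge classes, so $T=W$. Apply Proposition~\ref{span} and Theorem~\ref{key} with $F=\Q$ and $v=f$. They show that every non-zero $\Qb$-linear form in $a,b,c,d$ has a transcendental value.

In case (b), $T$ is the space of endomorphisms of $H_1$ of trace zero. Take $v=f-\frac12\operatorname{Tr}f$. It is non-zero, so $q(v)=\deg v>0$. The same argument shows that $1,a-d,b,c$ are linearly independent over $\Qb$. Since $a+d\in\Z$, so are $1,a,b,c$.
\end{proof}

\subsection{Proof of Corollary~\ref{hyp}}
\begin{proof}
The two Legendre curves have the same smooth reduction. The crystalline realization of its identity map is parallel transport for the Gauss--Manin connection between $\lambda_0$ and $\lambda_1$ \cite{BO83}. Use the basis formed by $dx/y$ and its derivative with respect to $\lambda$. In the dual basis, the matrix of parallel transport is $\mathsf Y(\lambda_1)\mathsf Y(\lambda_0)^{-1}$, where $\mathsf Y$ is the Wronskian matrix of $y_1,y_2$. Since $\mathsf Y(\lambda_0)\in\mathrm{GL}_2(\Qb)$, the assertion follows from Theorem~\ref{ell}(a).
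\end{proof}

\begin{thebibliography}{DKSS13}

\bibitem[AF22]{AF22} Ancona, G.; Fratila, D.: Algebraic classes in mixed characteristic and Andr\'e's $p$-adic periods, arXiv:2207.09213.

\bibitem[An89]{An89} Andr\'e, Y.: \textit{$G$-functions and geometry}, Vieweg, 1989.

\bibitem[An90]{An90} Andr\'e, Y.: $p$-adic Betti lattices, in \textit{$p$-adic analysis (Trento, 1989)}, Lecture Notes in Math. 1454, Springer, 1990.

\bibitem[An96]{An96} Andr\'e, Y.: On the Shafarevich and Tate conjectures for hyperk\"ahler varieties, \textit{Math. Ann.} \textbf{305} (1996), 205--248.

\bibitem[Ba75]{Ba75} Baker, A.: \textit{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem[BO83]{BO83} Berthelot, P.; Ogus, A.: $F$-isocrystals and de Rham cohomology I, \textit{Invent. Math.} \textbf{72} (1983), 159--199.

\bibitem[Be76]{Be76} Bertrand, D.: S\'eries d'Eisenstein et transcendance, \textit{Bull. Soc. Math. France} \textbf{104} (1976), 309--321.

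\bibitem[BG06]{BG06} Bombieri, E.; Gubler, W.: \textit{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem[BC16]{BC16} Bost, J.-B.; Charles, F.: Some remarks concerning the Grothendieck period conjecture, \textit{J. reine angew. Math.} \textbf{714} (2016), 175--208.

\bibitem[Ch95]{Ch95} Chai, C.-L.: Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli, \textit{Invent. Math.} \textbf{121} (1995), 439--479.

\bibitem[Ch14]{Ch14} Charles, F.: On the Picard number of K3 surfaces over number fields, \textit{Algebra Number Theory} \textbf{8} (2014), 1--17.

\bibitem[COU01]{COU01} Clozel, L.; Oh, H.; Ullmo, E.: Hecke operators and equidistribution of Hecke points, \textit{Invent. Math.} \textbf{144} (2001), 327--351.

\bibitem[De70]{De70} Deligne, P.: \textit{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

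\bibitem[De72]{De72} Deligne, P.: La conjecture de Weil pour les surfaces K3, \textit{Invent. Math.} \textbf{15} (1972), 206--226.

\bibitem[De82]{De82} Deligne, P.: Hodge cycles on abelian varieties, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[DKSS13]{DKSS13} Dvir, Z.; Kopparty, S.; Saraf, S.; Sudan, M.: Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, \textit{SIAM J. Comput.} \textbf{42} (2013), 2305--2328.

\bibitem[Fa83]{Fa83} Faltings, G.: Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, \textit{Invent. Math.} \textbf{73} (1983), 349--366.

\bibitem[Fo18]{Fo18} Fonseca, T. J.: Higher Ramanujan equations and periods of abelian varieties, arXiv:1807.11044.

\bibitem[HM79]{HM79} Howe, R.; Moore, C.: Asymptotic properties of unitary representations, \textit{J. Funct. Anal.} \textbf{32} (1979), 72--96.

\bibitem[Ka81]{Ka81} Katz, N.: Serre--Tate local moduli, in \textit{Surfaces alg\'ebriques}, Lecture Notes in Math. 868, Springer, 1981.

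\bibitem[Lo16]{Lo16} Lombardo, D.: On the $\ell$-adic Galois representations attached to nonsimple abelian varieties, \textit{Ann. Inst. Fourier} \textbf{66} (2016), 1217--1245.

\bibitem[MP15]{MP15} Madapusi Pera, K.: The Tate conjecture for K3 surfaces in odd characteristic, \textit{Invent. Math.} \textbf{201} (2015), 625--668.

\bibitem[Me72]{Me72} Messing, W.: \textit{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Oe82]{Oe82} Oesterl\'e, J.: R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\Z_p^N$, \textit{Invent. Math.} \textbf{66} (1982), 325--341.

\bibitem[Oh02]{Oh02} Oh, H.: Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, \textit{Duke Math. J.} \textbf{113} (2002), 133--192.

\bibitem[OA26a]{OA26a} OpenAI: Milne's rationality conjecture for abelian varieties, preprint, September 2026, github.com/openai/math.

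\bibitem[OA26b]{OA26b} OpenAI: Monodromy and algebraic relations among periods, preprint, December 2026.

\bibitem[PR94]{PR94} Platonov, V.; Rapinchuk, A.: \textit{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[W\"u89]{Wu89} W\"ustholz, G.: Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen, \textit{Ann. of Math.} \textbf{129} (1989), 501--517.

\bibitem[Xi26]{Xi26} Xiang, L.: Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values, arXiv:2612.21001.

\bibitem[Za83]{Za83} Zarhin, Yu. G.: Hodge groups of K3 surfaces, \textit{J. reine angew. Math.} \textbf{341} (1983), 193--220.

\end{thebibliography}
\end{document}
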